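# The Anderson model conducts no better than a resistor network

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Anderson model at arbitrary disorder we prove that the mean square displacement is at most Ct, in every dimension and for all times. On a wire with W sites per cross-section, the localization length is at most CW. In dimension two we prove exponential dynamical localization, and a bound on the localization length of strips that does not depend on the width.

## 1. Results

Let H = H₀ + V, where H₀ is the adjacency operator and the V_x are i.i.d. with density ρ. We assume throughout that

*ρ has bounded variation, vanishes outside [v₋,v₊], and is bounded below by a positive constant on each compact subset of (v₋,v₊).*

The uniform law on any interval, however short, qualifies. Let J be a compact subset of (v₋−2d, v₊+2d), the interior of the spectrum on ℤ^d. Constants depend only on d, ρ and J.

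**Theorem 1.** On ℤ^d, for every d and all t ≥ 0,
$$\mathbb E\sum_x|x|^2|e^{-itH}(x,0)|^2\le Ct .$$
Moreover η²Σ_x|x|² 𝔼|(H−E−iη)⁻¹(0,x)|² ≤ C for E∈J and 0<η≤1.

Now consider the wire ℤ×(ℤ/Mℤ)^{d−1}, d≥2, and put W=M^{d−1}. Let γ_W(E) be its smallest nonnegative Lyapunov exponent. Let 𝒢_n be the W×W block of (H_{[1,n]}−E)⁻¹ between slices 1 and n.

**Theorem 2.** For M≥M₀ and E∈J,
$$\mathbb E\|\mathcal G_n\|^{1/4}\le W^Ce^{-cn/W},\qquad \gamma_W(E)\ge c/W .$$

**Theorem 3.** Let d=2. On ℤ²,
$$\mathbb E\sup_t|e^{-itH}(x,y)|\le Ce^{-c|x-y|}.$$
On strips, γ_W(E)≥c for all E∈J and W≥M₀.

### Previous results

Bourgain's note on large Lie groups [B2] singles out the dependence of γ_W on W. It records the belief that this dependence is polynomial.

- **Wires.** The best published bound I know is Bourgain's γ_W ≥ exp(−CW log⁴W) [B1]. The bound c/W is stated as a conjecture in [BGV]. It is known perturbatively at fixed W [SB]. Drogin proved it for band matrices and GOE blocks [D], which have about W² random variables per slice.
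- **Transport.** Linear growth of the mean square displacement for d≥3 is the quantum diffusion problem in Simon's list [Si]. Diffusion is known up to times polynomial in the inverse disorder [ESY, BDH]. Outside the localized regimes, I know of no all-time upper bound better than Ct². Theorem 1 gives the upper half of the problem, in expectation. It covers the regime where [O1] obtains absolutely continuous spectrum. The lower half is not addressed here.
- **The plane.** The preprint [O2] proves pure point spectrum for the uniform law at every disorder. It expressly does not assert exponential decay, uniformity in energy, or dynamical localization.

### Credit for the method

The scattering energy of §2, its one-site comparison, and the use of a hierarchy of rare resonant cells all appear in [O2], for d=2 and the uniform law. Section 7 follows the strategy outlined there, which combines logarithmic capacity with an analytic test. That preprint also has a fixed-energy fractional moment bound. I have not determined whether it could yield Theorem 3 for the uniform law.

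The main new statement is Theorem 4(i) below, which holds in every dimension and uniformly in energy. Its local estimates (§§3–4) are proved from scratch. No result of [O1] or [O2] is used.

### Standard facts

We use Floquet theory, the Wegner estimate and the Combes–Thomas estimate. We also use the following facts about G(z)=(H−z)⁻¹, for bounded compactly supported densities. See [AM], [ASFH] and [St, §§4–7].

- **(F1)** For s<1 and any domain, the average of |G(x,y;z)|^s over V_x and V_y is at most C_s.
- **(F2)** The bound 𝔼|G(x,y;E+iη)|^{1/4} ≤ Ce^{−c|x−y|} holds on ℤ^d, uniformly in η>0, for E in the spectrum sufficiently near either endpoint.
- **(F3)** There is p₀ with the following property. Suppose the Green function of [−N,N]^d, for one sufficiently large N, satisfies 𝔼|G(0,y;z)|^{1/4} ≤ N^{−p₀} at all boundary points y. Then the bound in (F2) holds at z, with constants depending on N but not on z.
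- **(F4)** If the bound in (F2) holds uniformly on a bounded open interval I, then 𝔼 sup_t|(e^{−itH}1_I(H))(x,y)| decays exponentially.

## 2. The scattering energy

Let Λ be a finite discrete torus. An *absorption* is a function a:Λ→(0,∞). Put
$$G=(H-E-ia)^{-1},\qquad S=1+2i\sqrt a\,G\sqrt a .$$
The matrix G is symmetric and satisfies the Ward identity
$$\operatorname{Im}G=G^*aG.\tag{2.1}$$
Hence S is unitary and ‖√a G√a‖≤1. For real f define
$$e_x(f)=\sum_ya_y|G_{xy}|^2(f_y-f_x)^2,\qquad \mathcal E(f)=\tfrac12\sum_xa_xe_x(f)=\tfrac18\|[f,S]\|_{HS}^2 .$$
Write 𝓔(f,h) for the associated bilinear form. Let 𝒟(f)=Σ_{edges xy}(f_x−f_y)² be the classical Dirichlet form. Since [f,G]=G[H₀,f]G,
$$\mathcal E(f)\le(\min a)^{-2}\mathcal D(f).\tag{2.2}$$

Fix a small ε_d>0, depending only on d. Choose a smooth ρ₁, compactly supported in (v₋,v₊), with 0≤ρ₁≤(1−ε_d/2)ρ and ∫ρ₁≥1−ε_d. Attach *marks* ω_x∈{0,1} so that the pairs (V_x,ω_x) are i.i.d. and ℙ(V_x∈dv, ω_x=1)=ρ₁(v)dv.

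**Theorem 4.** Let E∈J, 0<η≤1 and a=η+bω, where b is deterministic with values in [0,1].

(i) On any torus with all sides at least C log(2/η), every deterministic f satisfies 𝔼𝓔(f) ≤ C𝒟(f).

(ii) For each ε>0 there is η₀>0 such that, if η+‖b‖_∞≤η₀, then 𝔼𝓔(f) ≤ ε𝒟(f) for finitely supported f on ℤ².

The plan is to start from (2.2) and lower the absorption. The next lemma measures the cost.

Fix all variables except V_x, which has a density ρ_x of bounded variation, and write 𝔼_x for its average. Let e_x^{v,t} be e_x with V_x replaced by v−it. Put
$$\operatorname{err}_x(f)=\int e_x^{v,1}\rho_x(v)\,dv+\int_0^1\!\!\int e_x^{v,t}\,|d\rho_x|(v)\,dt,\qquad
j_x(f)=\frac{\sum_ya_y|G_{xy}|^2(f_y-f_x)}{\sqrt{\operatorname{Im}G_{xx}}}.$$

**Lemma 5.** Let Ψ be smooth, convex and 1-Lipschitz, and let Z=𝓔(f,h). Then
$$\partial_{a_x}\mathbb E_x\Psi(Z)\le \operatorname{err}_x(f)+\operatorname{err}_x(h)+\mathbb E_x[\Psi'(Z)j_x(f)j_x(h)].\tag{2.3}$$
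In particular,
$$-\partial_{a_x}\mathbb E_x\mathcal E(f)\le 2\operatorname{err}_x(f)-\mathbb E_xj_x(f)^2.\tag{2.4}$$
Also, if a≤a′≤(1+ε)a, the energies for a and a′ agree within a factor e^{6ε}.

*Proof.* Normalize f_x=h_x=0. A superscript ° refers to the system with x deleted. Put w=−G°H₀δ_x. The Schur complement formulas are
$$G_{xx}=g:=\frac1{V_x-\zeta},\qquad G_{yx}=w_yg,\qquad G_{yy'}=G^\circ_{yy'}+w_yw_{y'}g .$$
Here ζ−ia_x does not depend on V_x or a_x. By (2.1), r:=Im ζ=a_x+Σa_y|w_y|².

Let p_f=Σa_y|w_y|²f_y and q_f=Σa_y|w_y|²f_y². Then e_x(f)=q_f|g|² and j_x(f)=p_f|g|/√r. Expanding the squares gives
$$\mathcal E(f)=\mathcal E^\circ(f)+\operatorname{Re}(cg)+(rq_f-p_f^2)|g|^2,\qquad c=\sum_{y,y'}a_ya_{y'}\overline{G^\circ_{yy'}}w_yw_{y'}(f_y-f_{y'})^2 .$$
The Ward identity gives $\overline{G^\circ}aw=\operatorname{Im}w$. With ξ_f=√a fw, it follows that $c-iq_f=-i\xi_f^T\overline{S^\circ}\xi_f$. Using r|g|²=Im g and polarizing, we get
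$$Z=Z^\circ+\operatorname{Re}(\beta g),\qquad \beta=-i\xi_f^T\overline{S^\circ}\xi_h+ip_fp_h/r,\qquad|\beta|\le2\sqrt{q_fq_h}.$$
Therefore
$$\partial_{a_x}Z=\operatorname{Re}(i\beta g^2)+j_x(f)j_x(h).$$
In particular |∂_{a_x}𝓔(f)|≤3e_x(f), which gives the last assertion.

The function F(v,t)=Ψ(Z°+Re[β/(v−it−ζ)]) is subharmonic for t≥0. Put P(t)=∫F(v,t)ρ_x(v)dv. Then
$$P''(t)\ge-\int\rho_x\,\partial_v^2F\,dv\ge-|\beta|\int|v-it-\zeta|^{-2}|d\rho_x|(v).$$
Also |P′(1)| ≤ |β|∫|v−i−ζ|⁻²ρ_x dv. Hence P′(0)=P′(1)−∫₀¹P″ ≤ err_x(f)+err_x(h), which is (2.3). Taking Ψ(z)=−z gives (2.4). ∎

## 3. Three local lemmas

Every linear combination of entries of G is a fractional linear function of each V_x, with its pole in the upper half-plane.

**Lemma 6.** Let F be such a function of a bounded variable V with density at most 1/δ, where δ≤1. Fix L≥1. With probability at least 1−4/K,
$$|F'(V)|\le(2K/\delta)|F(V)|,\qquad|F(-iL)|\le C_L(K/\delta)|F(V)|.$$

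*Proof.* With that probability, V is at distance at least δ/K from both the zero and the pole of F. The pole is at distance at least L from −iL. ∎

**Lemma 7 (shielding).** Let Z⊂Λ and Σ={z∈Z : dist(z,Z^c)≤2}. Let x∈Z∖Σ and y∉Z. Average over independent potentials on Σ whose densities have total variations summing to at most B, with B≥1. Let G′ belong to any fixed system that agrees with that of G outside Z. Suppose the potentials and absorptions of both systems are bounded by C on Σ. Then
$$a_x\mathbb E|G_{xy}|^2\le CB\sum_{z\in\Sigma}|G'_{zy}|^2 .$$

*Proof.* Let κ=1/B and ρ̄_z(v)=sup_{|s|≤κ}ρ_z(v+s). The product of the ρ̄_z has mass at most e². So the law of V|_Σ is at most a constant times a mixture of laws of v+s1_Σ, where v is fixed and s is Cauchy with width κ. It suffices to treat one such law.

Put ψ(s)=Gδ_y. By analyticity, its Cauchy average is ψ†=ψ(−iκ). Compare (2.1) at the entry (y,y) for ψ(s) and for ψ†. This gives Σ_z a_z Var ψ_z = κ‖ψ†‖²_Σ. Thus
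$$a_x\mathbb E|\psi_x|^2\le a_x|\psi^\dagger_x|^2+\kappa\|\psi^\dagger\|^2_\Sigma.$$

Let U be the set of sites of Z all of whose neighbours lie in Z, and let ψ′=G′δ_y. Then ψ†=1_{U^c}ψ′+G†r, with r supported on Σ and ‖r‖≤C‖ψ′‖_Σ. For ã=a+κ1_Σ we have ‖√ã G†√ã‖≤1. So the right side above is at most Cκ⁻¹‖ψ′‖²_Σ. ∎

**Lemma 8 (a bound state at energy E).** For E∈J there are a potential U on ℤ^d with values in a fixed compact subset of (v₋,v₊), a norm ‖y‖=Σγ_i|y_i|, and a real function φ with these properties:

(a) (H₀+U−E)φ=0, φ₀=1, and C⁻¹e^{−‖y‖} ≤ |φ_y| ≤ Ce^{−‖y‖}.

(b) If R≥2 and F is supported in {0<‖y‖≤R}, then ‖F‖₂ ≤ R^C‖(H₀+U−E)F‖_{ℓ²(ℤ^d∖0)}.

Finitely many norms suffice for all of J.

*Proof.* Write E=v+de with v∈(v₋,v₊) and |e|<2. On ℤ consider the potential ε1_{pℤ−1}, with ε small and p large. At energy 2cos k its discriminant is 2cos kp−ε sin kp/sin k. Each k=πl/p with 0<l<p is therefore an edge of an open gap. Choose such an edge near e.

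The edge solution sin k(n+1) does not vanish at 0. So the diagonal Green function g at 0 is unbounded near this edge. Add a small defect ϑδ₀ of suitable sign. The eigenvalues are then the solutions of g=−1/ϑ in the gaps, with at most one in each gap. On some interval of ϑ they form analytic branches e₀(ϑ),…,e_m(ϑ), with e₀ near e.

No difference e_k−e₀ with k≠0 is constant. Otherwise g would be periodic in the upper half-plane, although it is nonzero and tends to 0 at infinity. So generic ϑ₁,…,ϑ_d have two properties. First, Σ_i e_{k_i}(ϑ_i)=Σ_i e₀(ϑ_i) only when all k_i=0. Second, the eigenfunctions for the e₀(ϑ_i) have no zeros. These eigenfunctions are Floquet solutions on each half-line, so their moduli are comparable to e^{−γ_i|n|}.

Let U be the sum of the d one-dimensional potentials, plus the constant that puts the product eigenfunction φ at energy E. This gives (a), and E is a simple eigenvalue. Changing the constant handles nearby energies, so finitely many designs cover J.

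For (b), let Π be the spectral projection of H₀+U onto 0<|·−E|≤δ. In one dimension the Green functions at sites 0 and 1 are algebraic. The continuous parts of their spectral measures therefore have densities with finitely many integrable power singularities. On the bands, solutions grow at most linearly. So the continuous part of the spectral measure of δ_n gives mass at most C(1+|n|)²δ^c to any interval of length δ.

Spectral measures in d dimensions are convolutions of these. Hence Σ_{‖y‖≤R}Π_{yy} ≤ R^Cδ^c for small δ. Take δ=R^{−C′} and write F=αφ+F^⊥ with F^⊥⊥φ. With X=(H₀+U−E)F, we get
$$\|F^\perp\|\le\delta^{-1}\|X\|+(R^C\delta^c)^{1/2}\|F\|.$$
The condition F₀=0 gives |α|≤‖F^⊥‖. The relation ⟨φ,X⟩=0 bounds X₀ by the other entries of X. This proves (b). ∎

## 4. Traps

The *levels* are R₀,R₀²,R₀⁴,…, up to some top level, where R₀ is a large constant. The sides of the torus are at least C times the top level. For a level R put
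$$\lambda=e^{-R},\qquad K=e^{R^{1/3}},\qquad Q=\{\|y\|\le R\},\qquad P=e^{-10R|Q|}.$$
Let Q⁺ be Q together with its neighbours.

We realize the law of (V,ω) as a mixture. Independently, each site receives each *special label* (R,y), y∈Q, with probability e^{−10R}. Given that label, its mark is 0 and its potential has the following law:

- If y≠0, it is uniform on the interval with centre U_y and radius δ_*e^{‖y‖−R}.
- If y=0, it has a fixed smooth bump density with centre U₀ and radius δ_*.

Here δ_* is a small constant. All other sites are *ordinary*. Their law is chosen so that the total law of (V,ω) is unchanged, which is possible for large R₀. Given the mark, an ordinary potential has a density of total variation at most C.

When working at level R we forget all lower labels and count those sites as ordinary. Let σ be the remaining configuration of special labels.

A *trap* of level R centred at x is a set x+Q in which each site x+y has label (R,y). Traps are disjoint, because a label determines the level and the centre. Put
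$$k^R_x=1\{x\text{ is the centre of a level }R\text{ trap}\}+\lambda^{3/2}1\{x\text{ lies in a level }R\text{ trap}\}.$$
We use absorptions
$$a_x=b_x\omega_x+m_x(u+\tau k_x^R)+\sum_{R'>R}e^{-2R'}k_x^{R'},\tag{4.1}$$
where
$$u,\tau\le\lambda^2,\qquad m\le1,\qquad|\nabla\log m|\le1/R,\qquad\log(1/m_xu)\le R^{2d+3}.$$
Given the labels and marks, a is fixed and the potentials are independent. So Lemma 5 applies conditionally.

The next lemma says that a wave detected by a strong absorber is also detected by a trap.

**Lemma 9.** Suppose Q⁺ is ordinary, and condition on everything outside Q⁺. Let G¹ be G with V₀ replaced by −i. Let G^T be the Green function after inserting a trap centred at 0. For y₀∉Q⁺,
$$\mathbb E|G^1_{0y_0}|^2\le K^{-1/3}\sum_{y\in Q^+}\mathbb E|G_{yy_0}|^2+e^{CR^{2/3}}\mathbb E|G^T_{0y_0}|^2 .$$

*Proof.* In the system with the trap, let G° be the Green function with 0 deleted, extended by zero. Put ψ°=G°δ_{y₀} and w=δ₀−G°H₀δ₀. Then G^T_{0y₀}=w_{y₀}/(V₀−ζ). We first show that
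$$\max_Q|\psi^\circ|^2\le e^{CR^{2/3}}\,\mathbb E_0|G^T_{0y_0}|^2\tag{4.2}$$
outside an event 𝓑 of probability at most R^C/K. The event 𝓑 collects the exceptions in at most R^C uses of Lemma 6.

*Step 1: bounding G°.* Sites of Q⁺ with ‖y‖≥R−2log K have densities at most CK². For two such sites, |G°_{yy}|≤CK³. The identity (G°_{yz})²=−∂_{V_z}G°_{yy} then gives |G°_{yz}|≤CK³.

On D={0<‖y‖≤R−log K} we have |V−ia−U|≤C/K. Apply Lemma 8(b) to F=1_DG°δ_z:
$$\|F\|\le R^C\Big(1+\|F\|/K+\max_y|G^\circ_{yz}|\Big).$$
Here y ranges over endpoints of edges leaving D∪{0}. Use this first for z in the outer layer, and then, by symmetry, for z∈D. All entries of G° on Q⁺ are therefore at most K⁴.

*Step 2: the resonance is narrow.* Let φ̃ be φ restricted to the sites whose neighbours all lie in Q. Let r=(H−E−ia)φ̃, evaluated at V₀=U₀. By the choice of the intervals,
$$\operatorname{supp}r\subset Q,\qquad|r_y|\le C\lambda.\tag{4.3}$$
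We have w=φ̃−G°r and U₀−ζ=r^Tφ̃−r^TG°r. Also Im r^Tφ̃=−Σa_yφ̃_y²=O(λ²). Hence
$$|w_y-\tilde\varphi_y|\le K^5\lambda\ \text{ on }Q,\qquad|\zeta-U_0|\le K^5\lambda,\qquad\operatorname{Im}\zeta\le K^5\lambda^2 .$$
Integrating over V₀ gives
$$\mathbb E_0|G^T_{0y_0}|^2\ge cK^{-5}\lambda^{-2}|w_{y_0}|^2 .$$

*Step 3: bounding ψ°.* We have ∂_{V_y}w_{y₀}=−w_yψ°_y. For 0<‖y‖≤R−6log K, Step 2 gives |w_y|≥|φ_y|/2. Lemma 6 then gives |ψ°_y|≤CK|w_{y₀}|/λ.

Now let y,y′∈Q be adjacent, with norms at least R−7log K. Replace the potentials at y, y′ and their neighbours by −iL, where L is a large constant. Entries of G° between these sites are then at most 1/L. The equations at y and y′ give |G°_{yy′}|=L⁻²+O(L⁻³).

Applying Lemma 6 to these boundedly many variables in turn gives |G°_{yy′}|≥K^{−C} for the actual potentials. Since ∂_{V_{y′}}ψ°_y=−G°_{yy′}ψ°_{y′}, Lemma 6 gives |ψ°_{y′}|≤K^C|ψ°_y|. Every remaining site of Q is reached in O(log K) such steps. As K^{C log K}=e^{CR^{2/3}}, (4.2) follows.

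*Step 4: the ordinary system.* Couple it to the trap system with the same variables off Q. Put ψ¹=G¹δ_{y₀} and M=K^{1/4}. We split into three events.

First suppose |G¹_{0y}|>M for some y∈Q⁺. For bounded real values v,v′ of V₀, the Schur formulas give
$$|G_{yy_0}(v)-G_{yy_0}(v')|\ge c|v-v'|\,|G^1_{0y}\psi^1_0| .$$
Averaging the square gives 𝔼|G¹_{0y}ψ¹₀|²≤C𝔼|G_{yy₀}|². So this event contributes at most CM⁻²Σ_y𝔼|G_{yy₀}|².

Next suppose all |G¹_{0y}|≤M and 𝓑 fails. The vector (G¹)⁻¹ψ°−δ_{y₀} is supported in Q, and its entries are at most C max_Q|ψ°|. So |ψ¹₀|≤R^CM max_Q|ψ°|, and (4.2) applies.

Finally suppose all |G¹_{0y}|≤M and 𝓑 occurs. Let G′ use an independent ordinary sample on Q⁺. The resolvent identity gives |ψ¹₀|≤CMΣ_{y∈Q⁺}|G′_{yy₀}|. By independence, the contribution is at most R^CM²K⁻¹Σ_y𝔼|G_{yy₀}|².

Adding the three contributions proves the lemma. ∎

**Proposition 10.** For the absorption (4.1),
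$$\sum_x\mathbb E[m_xu\operatorname{err}_x]\le CK^{-1/4}(\mathbb E\mathcal E+\mathcal D)\qquad\text{if }u\le\tau P\lambda^{1/4},$$
$$\sum_x\mathbb E[m_x\tau k^R_x\operatorname{err}_x]\le CK^{-1/4}(\mathbb E\mathcal E+\mathcal D)\qquad\text{if }u\ge\tau P\lambda^{1/4}.$$

*Proof.* Let X=𝔼Σ_x m_xe_x. Let Y and Y₀ be the same quantity restricted to level R traps and to their centres, respectively. Then
$$uX+\tau\lambda^{3/2}Y+\tau Y_0\le2\mathbb E\mathcal E.$$
Both claims follow by substitution from three bounds on 𝔼Σ m_x err_x:

- (a) Over all sites, it is at most K^{−1/4}X+e^{CR^{2/3}}(Y₀/P+𝒟).
- (b) Over level R traps, it is at most R^Cλ⁻¹P(X+𝒟).
- (c) Over their centres, it is at most R^C(λ²Y+𝒟).

*From columns to energies.* Lemmas 7 and 9 concern one column y. We multiply them by a_y(f_y−f_x)² and sum over y outside a connected set Z∋x containing all the changes.

By (2.1), the omitted y∈Z contribute at most (osc_Z f)² Im G_{xx}. Moving the base point from x to z∈Z costs a factor 2 and a term 2(osc_Z f)² Im G_{zz}. We have a_x Im G_{xx}≤1 and 𝔼_z Im G_{zz}≤π‖ρ_z‖_∞. Also (osc_Z f)² is at most |Z| times the Dirichlet energy of f in Z. These estimates produce the 𝒟 terms in (a)–(c), and we do not display them below.

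The definition of err_x gives
$$\mathbb E[\operatorname{err}_x\mid\sigma]\le R^C\,\mathrm{TV}(\rho_x)\,\sup_{v,\ 0\le t\le1}(t+m_xu)\,\mathbb E[e_x^{v,t}\mid\sigma],\tag{4.4}$$
where TV(ρ_x) is read as a constant at ordinary sites. Lemma 7 controls the supremum. Let N_x be the graph ball of radius C₁R about x, with C₁ a large constant.

*Sites for which N_x is ordinary.* Apply Lemma 7 to the ball of radius 2 about x, with all potentials of G′ on that ball equal to −i. Apply Lemma 6 successively, with a large constant in place of K. For z in the ball, this bounds |G′_{zy}|² by C times the mean of |G_{zy}|² with only V_z set to −i.

Now apply Lemma 9, centred at z. Inserting a trap at z is injective on configurations σ. It changes the absorption only on z+Q, and it multiplies the probability by at least P. Summing over x and σ gives (a) for these sites, with room to spare.

*Other sites.* Let R′≥R be the highest level in N_x. Let Z be the union of N_x and all traps that meet it. Let σ′ be σ with the labels in Z erased. Since traps are disjoint, the absorption outside Z is unchanged. Every density in Z has variation at most Ce^{R′}. Lemma 7 and (4.4) give
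$$\mathbb E[\operatorname{err}_x\mid\sigma]\le R'^Ce^{2R'}\sum_{|z-x|\le CR'}\mathbb E[e_z\mid\sigma'].$$

Given x and σ′, the configuration σ is determined by its special labels in N_x and by which of them belong to traps. Each erased label of level R″ contributes a factor at most 2e^{−10R″} to ℙ(σ)/ℙ(σ′). Summed over all σ with highest level R′, these ratios total at most R′^Ce^{−10R′}. Also m_x≤Ce^{R′}m_z. So these sites contribute at most λ⁶(X+𝒟). This completes (a).

*Proof of (b).* Use the same erasure. The trap containing x has at most R^C positions, and it contributes a factor at most 2P to the ratio. If N_x contains no other special label, the set Σ in Lemma 7 is ordinary. Then B≤R^C, while TV(ρ_x)≤C/λ, and we get the bound in (b). Configurations with further special labels contribute at most Pλ⁶(X+𝒟), as above.

*Proof of (c).* Let the centre be 0. Its density is smooth, so in the notation of Lemma 5,
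$$\operatorname{err}_0\le R^Cq_f(1+|\zeta|)^{-2}\le R^C\,\mathbb E_0\big[(V_0-U_0)^2e_0\big].$$
For y∉Q we have φ̃^T(H−E−ia)Gδ_y=0. The deterministic bound (4.3) therefore gives
$$|V_0-U_0||G_{0y}|\le C\lambda\sum_{z\in Q}|G_{zy}|.$$
Squaring and summing proves (c). ∎

## 5. Proofs of Theorem 4(i) and Theorem 1

Put u_R=λ^{9/4}P. If η≥u_{R₀}, use (2.2). Otherwise take as top level the last R with u_R≥η. This level is at most log(1/η).

The *initial state of level R* is (4.1) with m=1, u=u_R and τ=λ². For R=R₀, (2.2) gives 𝓔≤C𝒟. At each level we perform three steps:

1. Decrease u and τ in proportion until u=max(u_{R²},η).
2. Decrease τ alone to u/R².
3. Set τ=0.

We arrive at the initial state of the next level or, after the top level, at a=η+bω.

Parametrize steps 1 and 2 by −log τ. They last a time at most R^C. By (2.4) and Proposition 10, the derivative of 𝔼𝓔 is at most CK^{−1/4}(𝔼𝓔+𝒟). Step 3 costs a factor 1+C/R², by Lemma 5. These losses are summable over the levels. For any two states on this path,
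$$\mathbb E\mathcal E_{\rm later}(f)\le(1+o(1))\,\mathbb E\mathcal E_{\rm earlier}(f)+o(1)\mathcal D(f).\tag{5.1}$$
Here o(1) is bounded, and it tends to 0 as the level of the earlier state grows, uniformly in all other data. This proves Theorem 4(i). ∎

*Proof of Theorem 1.* Take b=0 on a torus of side N. Apply Theorem 4(i) to the real and imaginary parts of (N/2π)e^{2πix_j/N}. Translation invariance and Fatou's lemma, as N→∞, give
$$\eta^2\sum_x|x|^2\mathbb E|G_{0x}|^2\le C\qquad(E\in J).$$
Near the spectral edges the same bound follows from (F2), since η²|G_{0x}|²≤|G_{0x}|^{1/4}.

For E outside the spectrum, let r=η+dist(E,spectrum). The Wegner estimate gives 𝔼‖Gδ₀‖²≤C/r. Since x_jGδ₀=G[H₀,x_j]Gδ₀, we get 𝔼‖x_jGδ₀‖²≤Cr⁻³. Altogether,
$$\int_{\mathbb R}\sum_x|x|^2\,\mathbb E|G_{0x}|^2\,dE\le C\eta^{-2}.$$

Let 𝓜(t) be the mean square displacement. Plancherel's theorem with η=1/t gives t⁻¹∫₀^t𝓜≤Ct for t≥1.

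Now 𝓜(t) is the sum over j of the squared trace-per-volume Hilbert–Schmidt norms of [x_j,e^{−itH}]. That norm is invariant under multiplication by e^{−isH} on either side. So √𝓜 is subadditive. Averaging 𝓜(t)≤2𝓜(s)+2𝓜(t−s) over s∈[0,t] gives 𝓜(t)≤Ct. For t≤1 use 𝓜(t)≤Ct². ∎

## 6. Barriers and the proof of Theorem 2

We treat the wire and ℤ² together. *Slices* are the level sets of x₁ on the wire and of |x|_∞ on ℤ². A *block* of thickness ℓ consists of ℓ consecutive slices. We need three tools.

**Cutoffs.** Call a block B *good* if every path across it uses at least ℓ/4 edges with both ends marked. If a self-avoiding crossing with n edges violates this, it has at least n/4 unmarked sites. Counting paths shows that, for small ε_d, B is good with probability at least 1−|B|e^{−ℓ}.

On a good block, let χ be 4/ℓ times the least number of such edges on a path from the first slice, truncated at 1. Extend χ by 0 before B and by 1 after B. For any κ>0, with β=κω1_B,
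$$[H_0,\chi]=\sqrt\beta\,\mathcal J\sqrt\beta,\qquad\|\mathcal J\|\le C/(\kappa\ell).\tag{6.1}$$

**Shifts.** Replace V_x by V_x+s_xω_x, with small deterministic s_x. The density of an ordinary potential changes by O(|s_x|), and only where it is bounded below. By Cauchy–Schwarz, every function Φ≥0 of (σ,V) satisfies
$$\mathbb E\Phi\le e^{C\sum s_x^2}(\mathbb E_{\rm shifted}\Phi^2)^{1/2}.\tag{6.2}$$
The same holds with the two laws exchanged.

**Averaging.** Suppose G has absorption at least β, where β has finite support. Put G_s=(G⁻¹+(s+i)β)⁻¹. This replaces the absorption β by the shift sβ. With z=(s+i)/(s−i) and the contraction S_β=1+2i√βG√β,
$$G_s=G+2iz\,G\sqrt\beta(1-zS_\beta)^{-1}\sqrt\beta\,G .$$
Let ν be the standard Cauchy law of s, under which z is uniform on the circle. Then
$$\int\|T_1(G_s-G)T_2\|_{HS}^{1/2}d\nu\le C\|T_1G\sqrt\beta\|_{HS}^{1/2}\|\sqrt\beta GT_2\|_{HS}^{1/2}.\tag{6.3}$$
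This is a version of the dissipative resolvent bound in [AENSS].

To prove it, note that ⟨ξ,(1−zS_β)⁻¹ξ⟩ has positive real part in the disc. The mean value property for its square root bounds the mean of its modulus to the power 1/2 by √2‖ξ‖. Polarize to treat two different vectors. Then test against independent Gaussian vectors g,g′, using 𝔼|⟨g,Tg′⟩|^{1/2}≍‖T‖_{HS}^{1/2}.

**Proposition 11.** Take consecutive blocks B₁⁻,B₁⁺,O₁,B₂⁻,…,B_n⁻. Suppose those with index k have large thickness ℓ_k and volume at most Cℓ_k². Put β_k^±=ℓ_k⁻¹ω1_{B_k^±}.

Let G_k^♯ be the Green function of the whole graph with absorption η+β_k⁺+β_{k+1}⁻. It uses the given variables on B_k⁺∪O_k∪B_{k+1}⁻ and fresh independent variables elsewhere. Suppose
$$T_k=\sqrt{\beta_{k+1}^-}\,G_k^\sharp\sqrt{\beta_k^+}\quad\text{satisfies}\quad\mathbb E\|T_k\|_{HS}^2\le\varepsilon.$$
Let G be the Green function at E+iη of a finite region that contains these blocks and ends with B_n⁻. Let o lie in or before the first slice of B₁⁻, and let y lie in the last slice. Then
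$$\mathbb E|G_{yo}|^{1/4}\le C^n\eta^{-1/2}\Big(\varepsilon^{(n-1)/8}+\sum_k\ell_ke^{-\ell_k/2}\Big).$$

*Proof.* Put β_k=β_k⁻+β_k⁺, and let s₁,…,s_{n−1} be independent and uniform on [−1,1]. Assume all blocks B_k^± are good.

Let ψ_k be the Green column at o for the region ending with B_k⁻, with shifts s_jβ_j for j<k and absorption η+β_k⁻. Put h_k=‖√β_k⁻ψ_k‖.

Let Ĝ be the Green function defining ψ_{k+1}, but with s_k=−i. Use the cutoff χ of B_k⁻. Then Ĝδ_o=(1−χ)ψ_k+Ĝ[H₀,χ]ψ_k. By (6.1),
$$\|\sqrt{\beta_k}\hat G\delta_o\|\le Ch_k .$$

Next use the cutoff χ of B_k⁺. Let G′ belong to the system that agrees with that of G_k^♯ before B_k⁺, and with that of Ĝ from B_k⁺ onward. Then χĜ=G′χ+G′[H₀,χ]Ĝ. With T′=√β_{k+1}⁻G′√β_k⁺, this gives
$$\|\sqrt{\beta^-_{k+1}}\hat G\delta_o\|\le C\|T'\|h_k,\qquad\|\sqrt{\beta_{k+1}^-}\hat G\sqrt{\beta_k}\|_{HS}\le C\|T'\|_{HS}.$$
The mirror identity in B_{k+1}⁻ gives ‖T′‖_{HS}≤C‖T_k‖_{HS}.

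By (6.3), the s_k-average of h_{k+1}^{1/2} is therefore at most C‖T_k‖_{HS}^{1/2}h_k^{1/2}. The T_k are independent of each other and of the shifts, and h₁≤1/η. Thus
$$\mathbb E[h_n^{1/2};\text{ all good}]\le\eta^{-1/2}(C\varepsilon^{1/4})^{n-1}.$$
A last use of the cutoff in B_n⁻ gives |G_{yo}|≤Ch_n/η in the shifted system. If some block is not good, use |G_{yo}|≤1/η. Finally, (6.2) removes the shifts at cost C^n. ∎

*Proof of Theorem 2.* Take ℓ_k=C₀W, η=W⁻⁴⁸ and n=⌈40 log W⌉. The side condition in Theorem 4(i) holds for large M.

Let f rise linearly from 0 to 1 across O_k. On a long torus, let it return slowly to 0 far away, and let the length tend to infinity. Theorem 4(i) gives
$$\mathbb E\|T_k\|^2_{HS}\le CW/\ell_k=C/C_0.$$
For large C₀, Proposition 11 gives 𝔼|G_{yo}|^{1/4}≤CW⁻¹⁶ on a segment of length n₀≍W log W.

By the resolvent identity and (F1), removing η changes this moment by at most Cη^{1/4} times the volume. Hence F(n)=𝔼‖𝒢_n‖^{1/4} satisfies F(n₀)≤CW⁻⁷.

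The matrix 𝒢_{m+n+1} factors as 𝒢_m, times the diagonal Green block of slice m+1, times an independent copy of 𝒢_n. Averaging over that slice with (F1) gives
$$F(m+n+1)\le CW^2F(m)F(n).\tag{6.4}$$
Together with F≤CW², this gives F(n)≤W^Ce^{−cn/W}.

Up to sign and transposition, 𝒢_n⁻¹ is a W×W block of the n-step transfer matrix. The W-th singular value of that matrix is therefore at least ‖𝒢_n‖⁻¹. Hence γ_W≥c/W. ∎

## 7. The plane

Let d=2 and b=0. For the initial state of level R on ℤ², define
$$D_R=\tfrac12\sum_yy_1^2\,\mathbb E\,a_0a_y|G_{0y}|^2 .$$
By Combes–Thomas, this is the limit on large tori of 𝔼𝓔(f)/|Λ|, where f is the distance to the line x₁=0. So (5.1) gives D_R≤C, and D_{R′}≤D_R+o(1) for R′>R. In this section o(·) refers to R→∞, uniformly in E∈J and in the top level.

**Proposition 12.** For each δ>0 there is c(δ)>0 such that, for all large R below the top level, D_R≥δ implies D_{R²}≤D_R−c(δ).

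*Proof.* Write |x| for the sup norm. Let L=⌈u_R^{−C₂}⌉, with C₂ a large constant. Let A be a large integer depending on δ. Put N=10A²L and θ_*=10 log L. We work on a very large torus.

Use (4.1) with u=u_R, τ=λ² and m=e^{−θ}. There are three profiles, each interpolated linearly in |x|:

- θ⁰=0.
- θ¹ equals θ_* on 𝒞={2L<|x|<3A²L}, and vanishes for |x|≤L and for |x|≥4A²L.
- θ² equals θ_* for |x|≤2L, and equals θ¹ elsewhere.

Choose f and φ with bounded gradients. Let f=x₁ for |x|≤8A²L and f=0 for |x|≥N. Let φ=x₁ for |x|≤2L and φ=0 for |x|≥3L. Put
$$\Delta=\mathbb E\mathcal E_{\theta^0}(f)-\mathbb E\mathcal E_{\theta^2}(f),\qquad Z=\mathcal E_{\theta^1}(f,\varphi).$$

A site lies in a higher-level trap with probability at most L⁻¹⁰. Hence
$$\mathbb E\,a_x\operatorname{Im}G_{xx}\le CL^{-10}\quad\text{wherever }\theta_x=\theta_*.\tag{7.1}$$

*Step 1: it suffices to show Δ≥c(δ)L².* Repeat θ² periodically with period 2N. The modified regions are separated by frames of thickness greater than L, on which a≥u_R. By Combes–Thomas, they influence one another by O(e^{−√L}). So the periodic state has energy per site D_R−Δ/(2N)²+o(1).

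Now increase θ linearly to the constant θ_*. By Proposition 10 this costs o(1). The resulting state lies on the path of §5, because u_RL⁻¹⁰>u_{R²}. Therefore D_{R²}≤D_R−Δ/(2N)²+o(1).

*Step 2: Δ controls Z.* Follow the linear path θ⁰→θ¹→θ². For a function h, let Γ(h) be the integral along the path of 𝔼Σ_x|ȧ_x|j_x(h)². Since θ_*K^{−1/4}→0, (2.4) and Proposition 10 give 𝔼𝓔(h)≤C𝒟(h) along the path. This remains true with any additional absorption bω. They also give
$$\Gamma(f)\le\Delta+o(L^2),\qquad\Gamma(\varphi)\le CL^2.$$

By (7.1), 𝔼|𝓔_{θ²}(f,φ)|=o(1). Integrate (2.3) between θ¹ and θ², with Ψ(z)=√(1+z²). Cauchy–Schwarz gives
$$\mathbb E|Z|\le CL\,(\Delta+o(L^2))^{1/2}+o(L^2).$$
It remains to prove that 𝔼|Z|≥c(δ)L².

*Step 3: an analytic function.* Let a be the absorption for θ¹. Let B={AL≤|x|<2AL} and β=(A²/L)ω1_B. For Im s≤0 define
$$G_s=(H-E-ia+s\beta)^{-1},\qquad S_s=1+2i\sqrt a\,G_s\sqrt a,\qquad F(s)=\operatorname{Tr}\big(\varphi\operatorname{adj}(S_s)[f,S_s]\big),$$
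where adj is the adjugate. The function F is bounded and analytic in the lower half-plane.

Put Z(s)=⅛Σ_{x,y}|(S_s)_{xy}|²(f_x−f_y)(φ_x−φ_y), so that Z(0)=Z. Symmetry of S_s gives Tr(φS_s^*[f,S_s])=−4Z(s). Since adj S=(det S)S^*+(1−S^*S)adj S,
$$F(s)=-4Z(s)\det S_s+\operatorname{Tr}\big(\varphi(1-S_s^*S_s)\operatorname{adj}(S_s)[f,S_s]\big).\tag{7.2}$$
For real s the matrix S_s is unitary, so |F(s)|=4|Z(s)|.

*Step 4: the value at s=−i.* Write G=G_{−i}, S=S_{−i} and T=√βG√a. Then 1−S^*S=4T^*T. Let I={|x|≤2L} and O={|x|≥3A²L}. With probability at least 1/2, all of the following hold:

1. B is good.
2. Σ_{x∈𝒞}a_x Im G_{xx}≤L⁻⁶.
3. ‖T‖²_{HS}≤C/log A.
4. ‖[f,S]‖_{HS}+‖[φ,S]‖_{HS}≤C_AL.
5. 𝓔_I:=½Σ_{x,y∈I}a_xa_y|G_{xy}|²(x₁−y₁)² ≥ δL²/2.

Items 2 and 4 follow from (7.1), Step 2 and Markov's inequality.

For item 3, take h equal to 1 on B, equal to 0 on I∪O, and linear in log|x| in between. Then 𝒟(h)≤C/log A, because d=2. Moreover ‖T‖²_{HS} is at most 𝓔(h), computed with absorption a+β, plus the sum in item 2.

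For item 5, consider the contribution of each x with |x|≤L/2. By Combes–Thomas it lies in [0,u_R^{−C}] and has mean D_R+o(1). Up to o(1), it depends only on the variables within distance u_R⁻² of x, apart from the negligible event of a nearby higher-level trap. Chebyshev's inequality gives item 5 when C₂ is large.

Work on this event. The cutoff of B gives 1_OG1_I=1_OG[H₀,χ]G1_I, and in (6.1) we have ‖𝒥‖≤CA⁻³. With items 2 and 3, this shows that S is within CA⁻³, in Hilbert–Schmidt norm, of a block diagonal matrix S_I⊕1_𝒞⊕S_O. Consequently
$$\|[f,S]\varphi\|\le CL^2,\qquad Z(-i)=\mathcal E_I+O(A^{-4}L^2).$$
Also ‖adj S‖≤1 and |det S|²≥1−C/log A. For A large in terms of δ, (7.2) gives |F(−i)|≥δL².

*Step 5: real shifts.* By item 4, for real s,
$$|F(s)|\le C_AL^2(1+\|S_s-S\|_{HS})^2.$$
By (6.3) and item 3, ∫log⁺(|F|/L²)dν≤C_A. Subharmonicity gives log|F(−i)|≤∫log|F|dν. Together these show that |Z(s)|≥c(δ)L² on at least half of [−1,1].

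By Fubini, some deterministic s∈[−1,1] has ℙ(|Z(s)|≥c(δ)L²)≥1/4. The cost of this shift in (6.2) is exp(CA⁶), which does not depend on R. So ℙ(|Z|≥c(δ)L²)≥c′(δ). This proves the proposition. ∎

*Proof of Theorem 4(ii).* Proposition 12 and the almost monotonicity of D_R give D_R→0, uniformly in E and in the top level. The same holds for the analogous quantity D′_R in the second coordinate.

Since ‖f(·+y)−f‖₂²≤(y₁²+y₂²)𝒟(f), the initial state of level R satisfies 𝔼𝓔(f)≤(D_R+D′_R)𝒟(f). Take η₀=u_R. Adding bω then changes this energy by a bounded factor, by Lemma 5. Apply (5.1) on large tori, pass to the limit, and choose R large. ∎

*Proof of Theorem 3.* Apply Proposition 11 on ℤ² with o=0 and ℓ_k=4^{n+k}. Let the three blocks of index k fill ℓ_k≤|x|<4ℓ_k. The final radius is N≍16^n. Take η=N^{−4p₀−12}.

A function changing linearly across O_k has 𝒟≤C. By Theorem 4(ii), the constant ε in Proposition 11 tends to 0 as n→∞. So for one large n, uniformly in E∈J, the boundary moments in (F3) at E+iη are at most N^{−p₀−1}.

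By the resolvent identity and (F1), they remain at most N^{−p₀} for all smaller imaginary parts. Now (F3) gives exponential decay of fractional moments for these spectral parameters. Combes–Thomas handles the larger imaginary parts. Choose J so large that (F2) covers the rest of the spectrum. The two spectral endpoints are almost surely not eigenvalues, so (F4) gives the first assertion.

For the strip, take n=⌈C₃ log W⌉. Apply the geometric resolvent identity three times: at the middle slice, at a box of radius n/4 around each middle site, and between that box and ℤ². Each entry of 𝒢_n becomes a sum of at most CWn² products of four Green functions. In each product, one factor is a planar Green function at distance at least n/5.

Hölder's inequality, (F1) and the limit η→0 give
$$\mathbb E\|\mathcal G_n\|^{1/16}\le CW^3n^2e^{-cn}\le W^{-7}$$
for large C₃. Inequality (6.4) also holds with exponent 1/16. Iterating it gives γ_W≥c(log W)/n≥c′. ∎
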